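# No critical slowing down for the planar random-cluster dynamics with $q$ close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath (FK) dynamics of the random-cluster model on $(\mathbb Z/n\mathbb Z)^2$. It mixes in time $O(\log n)$ when $p\ne p_c(q)$, and Ganguly and Seo proved cutoff for small $p$. At $p_c$, for non-integer $q\in(1,4)$, the best published upper bound is $n^{O(\log n)}$, and a power law had been expected. We prove that there is $q_0>1$ such that, for $1\le q\le q_0$, the spectral gap is bounded below by an absolute constant for every $n$ and every $p$, including $p_c$. In the same range we prove a log-Sobolev inequality with a polylogarithmic constant, polylogarithmic mixing, and $L^2$-cutoff with a bounded window. The proof is a renormalization argument showing that the part of the Dirichlet form carried by large clusters contracts from each scale to the next.

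## 1. Introduction and main result

Local dynamics are usually expected to slow down at a continuous phase transition. We show that the planar FK-dynamics does not when the cluster weight is close to one, although its correlations and its update rule both have polynomial tails at the critical point.

### 1.1. The random-cluster model

Let $\Lambda_n=(\mathbb Z/n\mathbb Z)^2$, $n\ge3$, with edge set $E_n$. For $p\in(0,1)$ and $q\ge1$, the random-cluster measure is
$$\phi(\omega)\propto p^{|\omega|}(1-p)^{|E_n\setminus\omega|}q^{k(\omega)},\qquad \omega\subset E_n,$$
where $k(\omega)$ is the number of connected components, or *clusters*, of $(\Lambda_n,\omega)$. The critical point is $p_c=\sqrt q/(1+\sqrt q)$ [BD]. See [G] for the FKG inequality, duality and the comparison of boundary conditions.

### 1.2. FK-dynamics

Each edge is resampled at rate one from its conditional law given the other edges. It becomes open with probability $p$ if its endpoints are otherwise connected, and with probability $p/(p+q(1-p))$ if they are not. We write $P_t$ for the transition kernel. The Dirichlet form is
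$$\mathcal E(h)=\sum_{e\in E_n}\mathbb E\operatorname{Var}\big(h\mid \omega(e'),\ e'\neq e\big).$$

### 1.3. Relaxation, mixing and cutoff

The spectral gap is the infimum of $\mathcal E(h)/\operatorname{Var}(h)$. We write $\operatorname{Ent}f=\mathbb E[f\log (f/\mathbb Ef)]$ and
$$t_{\rm mix}=\inf\Big\{t:\max_\omega\|P_t(\omega,\cdot)-\phi\|_{\rm TV}\le\tfrac14\Big\},\qquad \chi(t)=\max_\omega\Big\|\frac{P_t(\omega,\cdot)}{\phi}-1\Big\|_{L^2(\phi)}.$$
There is *$L^2$-cutoff* if $\chi$ falls from very large to very small values in a window that is negligible compared with its location.

### 1.4. Main result

**Theorem 1.1.** *There are absolute constants $q_0>1$ and $C$ such that, for all $q\in[1,q_0]$, $p\in(0,1)$, $n\geq3$ and all functions $h$,*
$$\operatorname{Var}(h)\le C\,\mathcal E(h).$$

**Theorem 1.2.** *For $q\in[1,q_0]$ and $p\in(0,1)$,*
$$\operatorname{Ent}(h^2)\le C_p(\log n)^9\,\mathcal E(h)\qquad\text{and}\qquad \log n-C_p\le t_{\rm mix}\le C_p(\log n)^{10},$$
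*where $C_p$ is bounded on compact subsets of $(0,1)$.*

**Corollary 1.3.** *For the same parameters, the FK-dynamics has $L^2$-cutoff with a bounded window.*

The new case is $p=p_c$, together with the uniformity near $p_c$. In particular, the dynamical critical exponent is zero.

Some restriction on $q$ is necessary. The test function $|\omega|$ bounds the gap by a constant over the specific heat [LiS], and the critical specific heat diverges at $q=2$ [FF]. Hence $q_0<2$.

Our $q_0$ is not explicit, and we do not reach the predicted range $q<2$. We also leave open whether $t_{\rm mix}$ has order exactly $\log n$ at $p_c$, and whether cutoff holds there in total variation.

### 1.5. Background and related work

For $p\ne p_c$, Blanca and Sinclair [BS] proved $O(\log n)$ mixing in the plane. Harel and Spinka [HS] treated the subcritical phase in higher dimensions. Ganguly and Seo [GS], whose paper is our starting point, proved total variation cutoff for small $p$ and asked for a log-Sobolev inequality. For integer $q$ and $p\neq p_c$ in the plane, such an inequality was obtained in [BCPSV].

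At $p_c$, polynomial upper bounds are known for $q=2,3$ [LS, GL1], and for $q=2$ on every graph [GJ]. For $q>4$, mixing on the torus is exponentially slow [GL1]. For non-integer $q\in(1,4)$, the best published bound we know is $t_{\rm mix}\le n^{O(\log n)}$, due to Gheissari and Lubetzky [GL2]. They also record the expectation that $t_{\rm mix}\approx n^z$ with $z>0$ for all $q\in(1,4]$. Theorem 1.2 shows that this fails near $q=1$.

On the other hand, the simulations of Deng, Garoni and Sokal [DGS] indicated a vanishing relaxation exponent for $q<2$, where the specific-heat exponent is negative (see [P] for recent work on the static exponents). Theorem 1.1 confirms their prediction for $q\le q_0$. A mean-field counterpart, for the Chayes–Machta dynamics, is proved in [BSZ].

## 2. Idea of the proof and organization of the article

Until Section 7 we assume $p\le p_c$, $n\ge100$ and $q=1+\varepsilon$, with $\varepsilon>0$ smaller than an absolute constant. The letters $c,C$ denote positive absolute constants.

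Distances are in the sup norm, $B(x,r)$ is the closed ball, and a *$w$-box* is a $w\times w$ square of vertices. For a vertex set $Q$, let $E(Q)$ be the set of edges with at least one endpoint in $Q$. Clusters are regarded as subgraphs. The *size* of a cluster is one plus its diameter.

### 2.1. Frozen clusters

We use the cluster marking of Chayes and Machta [CM], with a restriction on the size of marked clusters.

A *labelling* $\xi$ declares each vertex *free*, *wired* or *deleted*. Let $\mathbf P^\xi$ be Bernoulli($p$) percolation on the graph without the deleted vertices. Edges at deleted vertices count as closed.

For $w\in\{1,4,16,\dots\}\cup\{\infty\}$, call a cluster *eligible* if it has size less than $w$ and contains no wired vertex. For a set $F$ of eligible clusters of $\omega$, put
$$\mu_w^\xi(\omega,F)=\mathbf P^\xi(\omega)\,\varepsilon^{|F|}/Z_w(\xi).$$
The members of $F$ are called *frozen*. Summing over $F$ gives weight $q$ to each eligible cluster. Given $\omega$, eligible clusters are frozen independently with probability $\varepsilon/q$. Edges between two wired vertices are independent of everything else.

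Write $\phi^\xi=\mu^\xi_\infty$. Its $\omega$-marginal is the random-cluster measure with the wired vertices identified. The symbol $\mathbb E$ refers to $\phi^\xi$ with all vertices free, which extends $\phi$.

For a family $\sigma$ of clusters, $\xi\setminus\sigma$ denotes $\xi$ with the vertices of $\sigma$ deleted. The product form of the weights gives three Markov properties.

**(M1)** Given the family $\sigma$ of all clusters meeting a vertex set $U$, and which of them are frozen, the rest has law $\mu_w^{\xi\setminus\sigma}$.

**(M2)** Let $F_U$ be the set of frozen clusters meeting $U$. Given $F_U=\sigma$, the rest has law $\mu_w^{\xi^\sigma}$, where $\xi^\sigma$ is $\xi\setminus\sigma$ with all non-deleted vertices of $U$ wired. Moreover,
$$\mu_w^\xi(F_U=\sigma)=\varepsilon^{|\sigma|}\,\mathbf P^\xi(\text{the members of $\sigma$ are clusters})\,\frac{Z_w(\xi^\sigma)}{Z_w(\xi)}.\tag{2.1}$$

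**(M3)** Under $\phi^\xi$, given the set $F^+$ of frozen clusters of size at least $w$, the rest has law $\mu_w^{\xi\setminus F^+}$.

Let $\mathcal G(U)$ be the $\sigma$-field in (M1), and let $\Pi_U=\mathbb E[\,\cdot\mid\mathcal G(U)]$. By (M1), $\Pi_U$ maps functions of $\omega$ to functions of $\omega$.

Let $\mathcal F_Q$ be generated by $F_{Q^c}$ and the edges outside $E(Q)$, and set
$$V_Q(h)=\mathbb E\operatorname{Var}(h\mid\mathcal F_Q).$$
This quantity increases with $Q$. By (M2), given $\mathcal F_Q$, the rest of the configuration on $E(Q)$ has law $\phi^\xi$, where $\xi$ has no wired vertex in $Q$ and no free vertex outside $Q$.

### 2.2. The key ideas of the proof

The critical model is not a small perturbation of Bernoulli percolation at large scales. However, $\mu_{4w}^\xi$ is a small perturbation of $\mu_w^\xi$, because a $w$-box meets only $O(1)$ clusters of size about $w$ and each is frozen with probability $O(\varepsilon)$. By induction, $\mu_w^\xi$ has correlation length $O(w)$. So over any bounded range of scales, the critical model is nearly a local function of independent variables.

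Next, draw a grid and average $h$ over all clusters that avoid it. Let $\mathbf J$ be the block Dirichlet form of the result, at the scale of the grid. The clusters meeting a much sparser grid can be found by an algorithm that reads most blocks with small probability. An argument of Schramm and Steif [SS] then shows that $\mathbf J$ halves when the grid is thinned. The variance of $h$ is at most a constant times the sum of $\mathbf J$ over all scales, which gives Theorem 1.1.

For the entropy we repeatedly split rectangles in two, as in [C]. The obstacle, familiar from [GL2], is that many long clusters may link the two halves. We show that a function concentrated on such configurations has a large Dirichlet form.

### 2.3. Organization of the article

Section 3 proves the equilibrium estimates, and Section 4 constructs the product approximation. Section 5 contains the contraction across scales. Section 6 treats the entropy, and Section 7 concludes. Two general lemmas are proved in the Appendix.

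## 3. A priori bounds on crossings and correlations

For an integer $1\le r\le n/20$, let $\mathrm{Arm}(x,r)$ be the event that an open path joins $B(x,r)$ to $B(x,2r)^c$. Call a labelling *planar* if its free vertices lie in a square of side at most $n/2$.

Our only input about the critical model is the box-crossing estimate of [BD, Theorem 5 and Corollary 9]. It states that under the wired infinite-volume measure at $p_c$, rectangles of fixed aspect ratio are crossed the long way with probability bounded below. The bound there is explicit and uniform in $q\in[1,2]$; the uniformity also follows from [KT, Theorem 1]. By duality, FKG and monotonicity,
$$\phi^\xi(\mathrm{Arm}(x,r))\le1-c_0\quad\text{if $\xi$ is planar and has no wired vertex.}\tag{3.1}$$

In this section $w\le n/80$ is a power of $4$. A cluster is *large* if it has size at least $w$ and contains no wired vertex.

**Lemma 3.1.** *Let $v\in\{w,\infty\}$. If $w\ge16$, suppose that $\mu_v^{\xi'}(\mathrm{Arm}(x,w/8))\le1-c$ for every $x$ and every $\xi'$ obtained from $\xi$ by deleting all wired vertices and possibly others. Then the number $N$ of large clusters meeting a given $w$-box satisfies $\mu_v^\xi(N\ge k)\le Ce^{-c'k}$.*

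*Proof.* For $w\le4$ we have $N\le16$. Otherwise, cover the box by $O(1)$ balls $B(x,w/8)$. A large cluster meeting such a ball realizes $\mathrm{Arm}(x,w/8)$. Reveal the clusters of the wired vertices, and then those of the ball one at a time. By (M1), whenever a large cluster is found, the conditional probability of finding another is at most $1-c$. ∎

Suppose $\xi$ is planar and its free vertices are covered by $m$ $w$-boxes. Then (3.1), Lemma 3.1 and (M3) give
$$\|\phi^\xi-\mu_w^\xi\|_{\rm TV}\le\phi^\xi(F^+\ne\emptyset)\le C\varepsilon m.\tag{3.2}$$

**Proposition 3.2.** *The following hold for all labellings.*

*(a) Suppose $U$ is covered by $m$ $w$-boxes, and $\xi,\tilde\xi$ agree within distance $d\ge12w$ of $U$. Consider the joint law of $F_U$ and the edges with both endpoints in $U$. Its versions under $\mu_w^\xi$ and $\mu_w^{\tilde\xi}$ agree up to a factor $\exp(\pm Cme^{-d/2w})$.*

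*(b) The number $N$ of large clusters meeting a given $w$-box satisfies $\mu_w^\xi(N\ge k)\le Ce^{-ck}$.*

*Proof.* For disjoint vertex sets $X,Y$, let
$$\psi_w(X,Y)=\sup\left|\log\frac{Z_w(\xi_{00})Z_w(\xi_{11})}{Z_w(\xi_{01})Z_w(\xi_{10})}\right|.$$
The supremum is over labellings $\xi_{ab}$ that agree outside $X\cup Y$, depend only on $a$ in $X$, and depend only on $b$ in $Y$. By telescoping, $\psi_w$ is subadditive in each argument. Consider the statement

> $(H_w)$: if $X$ and $Y$ each lie in a $w$-box and are at distance $d\ge10w$, then $\psi_w(X,Y)\le e^{-d/w}$.

Since $Z_1\equiv1$, $(H_1)$ holds. We show that $(H_w)$ implies (a), (b) and $(H_{4w})$, with constants independent of $w$.

*Step 1: proof of (a).* In (2.1), only the ratio of partition functions differs between $\xi$ and $\tilde\xi$. Passing from $\xi$ to $\xi^\sigma$ changes labels only within distance $w$ of $U$. Summing $(H_w)$ over pairs of $w$-boxes gives the claim for $F_U$. Given $F_U$, the undetermined edges inside $U$ are independent Bernoulli($p$) variables under both measures.

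*Step 2: proof of (b).* Let $w\geq16$ and let $\xi'$ have no wired vertex. Obtain $\xi''$ from it by deleting everything outside $B(x,13w)$. By (a) with $U=B(x,w)$, followed by (3.2) and (3.1),
$$\mu_w^{\xi'}(\mathrm{Arm}(x,w/8)^c)\ge c\,\mu_w^{\xi''}(\mathrm{Arm}(x,w/8)^c)\ge c(c_0-C\varepsilon).$$
Now apply Lemma 3.1.

*Step 3: proof of $(H_{4w})$.* Partition the torus into rectangles, indexed by $j$, with sides between $w/2$ and $w$. Call a large cluster *new* if its size is less than $4w$. Assign each possible new cluster, by a fixed rule, to a rectangle that it meets.

For a set $S$ of indices, consider the model in which the clusters that may be frozen are those eligible for $\mu_w^\xi$ and the new clusters assigned to $S$. Let $\nu_S^\xi$ be its law, and let $s_j$ be the set of frozen new clusters assigned to $j$. Adding the indices one at a time gives
$$\log Z_{4w}(\xi)=\log Z_w(\xi)-\sum_j\log\nu^\xi_{\{1,\dots,j\}}(s_j=\emptyset).\tag{3.3}$$

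Given $(s_i)_{i\ne j}$, let $\xi'$ be $\xi$ with those clusters deleted. For a family $\sigma$ of new clusters assigned to $j$, the conditional probability of $s_j=\sigma$ is proportional to
$$\varepsilon^{|\sigma|}\mu_w^{\xi'}(\text{the members of $\sigma$ are clusters})=\varepsilon^{|\sigma|}\,\mathbf P^{\xi'}(\text{the members of $\sigma$ are clusters})\frac{Z_w(\xi'\setminus\sigma)}{Z_w(\xi')}.$$
This formula defines a law for every labelling $\xi'$. The weight of $\emptyset$ is $1$. By (b), the other weights sum to at most $\mu_w^{\xi'}(q^N)-1\le C\varepsilon$.

Suppose $\xi'$ is changed on a set of diameter at most $9w$, at distance $d$ from rectangle $j$. If $d\ge20w$, then by $(H_w)$ each weight changes by a factor $\exp(\pm Ce^{-d/w})$. So for every $d$, the law changes by at most $C\varepsilon e^{-d/w}$ in total variation.

We now use Dobrushin's comparison argument. Let $\xi,\tilde\xi$ differ only on a set $Y$ inside a $4w$-box. Couple the Gibbs samplers of $(s_j)$ for $\nu_S^\xi$ and $\nu_S^{\tilde\xi}$ optimally at each update. Take a stationary law of the coupled chain that has these two marginals. The disagreement probabilities $\delta_j$ satisfy
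$$\delta_j\le C\varepsilon e^{-d(j,Y)/w}+C\varepsilon\sum_ie^{-d(i,j)/w}\delta_i.$$
Multiplying by $e^{3d(j,Y)/4w}$ and maximizing over $j$ gives $\delta_j\le C\varepsilon e^{-3d(j,Y)/4w}$.

Finally, let $X,Y$ lie in $4w$-boxes and be at distance $d\ge40w$. The probabilities in (3.3) exceed $1/2$. For each $j$, apply the last bound to whichever of $X,Y$ is farther from $j$. That distance is at least $(d-w)/2$, so
$$\psi_{4w}(X,Y)\le 256e^{-d/w}+C\varepsilon\sum_je^{-3\max(d(j,X),d(j,Y))/4w}\le256e^{-d/w}+C\varepsilon e^{-d/4w}.$$
This is at most $e^{-d/4w}$ for small $\varepsilon$. ∎

Let $N_{x,r}$ be the number of components of $\omega\cap E(B(x,3r))$ that meet both $B(x,r)$ and $B(x,3r)^c$. We call them *crossing components*.

**Lemma 3.3.** *Suppose $\xi$ has no wired vertex in $B(x,3r)$. Under $\phi^\xi$, conditionally on the edges outside $E(B(x,3r))$, the event $\mathrm{Arm}(x,r)$ has probability at most $1-c$, and $\{N_{x,r}\ge k\}$ has probability at most $(1-c)^k$.*

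*Proof.* Let $\xi^1$ and $\xi^0$ be free on $B(x,3r)$, and respectively wired and deleted elsewhere. By monotonicity, it suffices to prove the first claim for $\phi^{\xi^1}$.

Fix a large absolute constant $M$. For $r<M$, all edges of $E(B(x,3r))$ are closed with probability bounded below. Otherwise choose $w$ with $M\le r/w<4M$. Compare $\phi^{\xi^1}$, $\mu_w^{\xi^1}$, $\mu_w^{\xi^0}$ and $\phi^{\xi^0}$ in turn, using (3.2) and Proposition 3.2(a). This gives
$$\phi^{\xi^1}(\mathrm{Arm}(x,r))\le1-c_0+CM^2e^{-M/4}+C\varepsilon M^2\le 1-c_0/2.$$

For the second claim, reveal the components meeting $B(x,r)$ one at a time. After each one, the unrevealed edges are dominated by $\phi^{\xi^1}$, and a further crossing component requires them to realize $\mathrm{Arm}(x,r)$. ∎

## 4. Auxiliary product measures and block estimates

### 4.1. Nested random grids

Fix a large integer $K$. In this section $c,C$ do not depend on $K$. Let $I$ be the largest integer with $n\ge100K^I$, and put $A_0=\mathbb Z/n\mathbb Z$.

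For $i<I$, start from a uniform point of $A_i$ and keep every $K$-th point until $\lfloor|A_i|/K\rfloor$ points have been kept. These form $A_{i+1}$. Each point is kept with probability at most $1/K$.

We have $|A_i|=\lfloor n/K^i\rfloor$. The gaps of $A_i$ are at least $K^i$ and sum to $n<(|A_i|+1)K^i$, so each is less than $2K^i$. Let $\Gamma_i$ be the set of vertices with at least one coordinate in $A_i$.

At level $i$ we use three kinds of rectangles, all with endpoints in $A_i$.

- A *tile* is a rectangle $[a_0,a_1)\times[b_0,b_1)$ spanning one gap in each direction.
- A *block* is a nonempty open rectangle $(a,a')\times(b,b')$ spanning at most $20$ gaps in each direction.
- A *cell* is a block spanning one gap in each direction.

Two tiles are one *step* apart if they touch, possibly at a corner. For a tile $T$ as above, number the points of $A_i$ consecutively and put $T^+=(a_{-10},a_{10})\times(b_{-10},b_{10})$. This block contains all tiles within nine steps of $T$.

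### 4.2. One change of scale

Fix the grids and a level $i$, and put $\ell=K^i$. Let $Q$ be a block of level $i+1$ if $i<I$, and let $Q=\Lambda_n$ if $i=I$. Below, $T$ ranges over the level-$i$ tiles meeting $Q$. The set $R_T=T^+\cap Q$ is a block of level $i$.

**Proposition 4.1.** *If $\varepsilon$ is small enough in terms of $K$, then every function $u$ of $\omega$ satisfies*
$$V_Q(u)\le C\sum_TV_{R_T}(u).\tag{4.1}$$
*If $i<I$, then also*
$$V_Q(\Pi_{Q^c\cup\Gamma_{i+1}}u)\le C\sum_T\Big(K^{-c}+\mathbf 1\{d(T,\Gamma_{i+1})\le\sqrt K\ell\}\Big)V_{R_T}(u).\tag{4.2}$$

The gain in (4.2) comes from the following variant of the Schramm–Steif inequality [SS], proved in the Appendix.

**Lemma 4.2.** *Let $u$ be a function of independent variables $(\zeta_T)$, and put $v_T=\mathbb E\operatorname{Var}(u\mid\zeta_{T'},\,T'\ne T)$. Suppose an adaptive algorithm reads each coordinate outside a fixed set $\mathcal T_0$ with probability at most $\delta$. If $\mathcal A$ is generated by what the algorithm reads, then*
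$$\operatorname{Var}\mathbb E[u\mid\mathcal A]\le3\sum_{T\in\mathcal T_0}v_T+6\sqrt\delta\sum_Tv_T.$$

*Proof of Proposition 4.1.* We choose $M$ large in terms of $K$, and then $\varepsilon$ small. Let $w$ be the largest power of $4$ not exceeding $\max(1,\ell/M)$. Then $Q$ is covered by $m\le C(KM)^2$ $w$-boxes. Condition on $\mathcal F_Q$, and let $\phi^\xi$ be the law of the rest.

*Step 1: large frozen clusters carry little information.* We claim that under $\phi^\xi$, every function $g$ of $\omega$ satisfies
$$\operatorname{Var}\mathbb E[g\mid F^+]\le K^{-1}\operatorname{Var}g.\tag{4.3}$$
The best constant here is the second eigenvalue of the reversible chain that samples $\omega$ given $F^+$, and then a new $F^+$ given $\omega$.

From a state $\sigma\ne\emptyset$, the expected cardinality of the next state is at most $\varepsilon(|\sigma|+Cm)\le|\sigma|/K$, by (M3) and Proposition 3.2(b). Hence the kernel restricted to $\{\sigma\ne\emptyset\}$ has spectral radius at most $1/K$. Eigenvalue interlacing gives (4.3).

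*Step 2: a product approximation.* Condition also on $F^+$, and let $\mu=\mu_w^{\xi\setminus F^+}$. Colour the tiles with nine colours so that touching tiles have different colours, and list them in order of colour. Let $X_T$ be the set of frozen clusters that meet $T$ and no earlier tile.

By (M2), $\mu$ can be sampled as follows. Draw each $X_T$ in turn, as $F_T$ under $\mu_w^{\xi_T}$, where $\xi_T$ records the earlier outcomes. Then fill in the undetermined edges independently.

Define $\tilde\mu$ by the same procedure, except that when drawing $X_T$ we treat all vertices farther than $\ell/2$ from $T$ as deleted. If $w=1$, then $\tilde\mu=\mu$. Otherwise Proposition 3.2(a) gives $|\log(\tilde\mu/\mu)|\le CK^2M^2e^{-M/4}$. For large $M$, therefore,
$$|\tilde\mu/\mu-1|\le1/K.\tag{4.4}$$

Assign each edge of $E(Q)$ to the tile of one of its endpoints in $Q$. Let $\zeta_T$ consist of the randomness used to draw $X_T$ and the Bernoulli variables of the edges assigned to $T$. These variables are independent and determine the sample from $\tilde\mu$.

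The outcome $X_T$ depends only on $\zeta_T$ and the outcomes in touching tiles of smaller colour. It is thus determined by the coordinates within eight steps of $T$. Its clusters lie in $Q$, within one step of $T$. It follows that resampling $\zeta_T$ does not change the data generating $\mathcal F_{R_T}$. Put $u_T=\mathbb E[u\mid\mathcal F_{R_T}]$. Since $u_T$ does not depend on $\zeta_T$,
$$v_T\le\tilde\mu\big((u-u_T)^2\big)\le2\mu\big((u-u_T)^2\big).\tag{4.5}$$
Averaged over the conditioning, the right side becomes $2V_{R_T}(u)$.

*Step 3: proof of (4.1).* By (4.3), $V_Q(u)\le2\,\mathbb E\operatorname{Var}_\mu u$. By (4.4) and the Efron–Stein inequality, $\operatorname{Var}_\mu u\le2\sum_T v_T$. Now apply (4.5).

*Step 4: proof of (4.2).* Let $g=\Pi_{Q^c\cup\Gamma_{i+1}}u$. All outside neighbours of $Q$ lie in $\Gamma_{i+1}$. Given the conditioning, $g$ is therefore determined by exploring the open paths from $\Gamma_{i+1}$ in the sampled part of the configuration. To learn the state of an edge at an explored vertex, read all coordinates within ten steps of that vertex's tile.

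Suppose $d(T,\Gamma_{i+1})>\sqrt K\ell$, and let $x\in T$. The coordinate $\zeta_T$ is read only if an open path joins $B(x,30\ell)$ to $B(x,\sqrt K\ell)^c$. The ball $B(x,\sqrt K\ell)$ lies in $Q$ and so contains no wired vertex. Apply Lemma 3.3 at the radii $30\ell\cdot4^j$, from the outside in. Under $\phi^{\xi\setminus F^+}$, the path has probability at most $CK^{-c}$. By (3.2) and (4.4), the same holds under $\tilde\mu$ when $\varepsilon$ is small.

Let $\theta_T$ be the coefficient in parentheses in (4.2), with $c\le1$ small enough. Lemma 4.2 and (4.4) give
$$\operatorname{Cov}_\mu(g,u)\le C(\operatorname{Var}_\mu g)^{1/2}\Big(\sum_T\theta_Tv_T+K^{-2}\operatorname{Var}_\mu u\Big)^{1/2}.$$
Since $\mathcal F_Q\subset\mathcal G(Q^c\cup\Gamma_{i+1})$, we have $V_Q(g)=\mathbb E\operatorname{Cov}(g,u\mid\mathcal F_Q)$. Decompose this covariance by conditioning on $F^+$. Then (4.3), (4.5) and Cauchy–Schwarz give
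$$V_Q(g)\le C\,V_Q(g)^{1/2}\Big(\sum_T\theta_TV_{R_T}(u)+K^{-2}V_Q(u)\Big)^{1/2}.$$
The last term is absorbed using (4.1). ∎

## 5. Contraction across scales

Fix a function $h$ of $\omega$. For a block $R$ of level $i$, define
$$J_i(R)=V_R(\Pi_{R^c\cup\Gamma_i}h),\qquad\mathbf J_i=\sum_RJ_i(R).$$

**Lemma 5.1.** *If $R$ is a block of level $i$ and $\Gamma_i\subset U\subset R^c\cup\Gamma_i$, then $V_R(\Pi_Uh)\le J_i(R)$.*

*Proof.* The set $U$ contains all outside neighbours of $R$. Resample the configuration given $\mathcal F_R$. The law of the new data on $E(R)$ depends only on the frozen clusters that contain such neighbours, and these are $\mathcal G(U)$-measurable.

An old cluster avoiding $U$ either lies in $R$ and is erased, or touches no edge of $E(R)$ and is unchanged. So the law of the new $\mathcal G(U)$-data depends only on the old $\mathcal G(U)$-data.

Thus the orthogonal projection $\mathbb E[\,\cdot\mid\mathcal F_R]$ preserves the range of $\Pi_U$, and the two projections commute. Hence $V_R(\Pi_Ug)\le V_R(g)$ for every $g$. Take $g=\Pi_{R^c\cup\Gamma_i}h$. ∎

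**Proposition 5.2.** *If $K$ is a large enough absolute constant, the average of $\mathbf J_i$ over the grids is at most $C2^{-i}\mathcal E(h)$.*

*Proof.* At level $0$, $J_0(R)=V_R(h)$ is at most the expected variance of $h$ given the edges outside $E(R)$. The set $E(R)$ has bounded size, so its conditional law is within a constant factor of a product measure. Efron–Stein gives $\mathbf J_0\le C\mathcal E(h)$, uniformly in $p$.

For a block $Q$ of level $i+1$, apply (4.2) to $u=\Pi_{Q^c\cup\Gamma_i}h$, and then apply Lemma 5.1. A given block $R$ arises as $R_T$ for boundedly many pairs $(T,Q)$, because $T$ must meet $R$ and $Q$ must contain it. Hence
$$\mathbf J_{i+1}\le C\sum_R\Big(K^{-c}+\mathbf 1\{d(R,\Gamma_{i+1})\le2\sqrt K\ell\}\Big)J_i(R).$$
Given $\Gamma_i$, only $O(\sqrt K)$ of its lines pass that close to $R$, and each is kept with probability at most $1/K$. The conditional mean of $\mathbf J_{i+1}$ is therefore at most $C(K^{-c}+K^{-1/2})\mathbf J_i$. This is at most $\mathbf J_i/2$ for large $K$. ∎

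From now on $K$ is fixed.

**Proposition 5.3.** *We have $\operatorname{Var}h\le C\mathcal E(h)$. Moreover, for every $r\ge1$,*
$$\sum_{x\in\Lambda_n}V_{B(x,r)}(h)\le Cr^2\mathcal E(h).\tag{5.1}$$

*Proof.* For a cell $D$, let $G(D)=\mathbb E\operatorname{Var}(h\mid\mathcal G(D^c))$. Let $\mathbf G_i$ be the sum of $G(D)$ over the cells of level $i$, so that $\mathbf G_0=0$.

Let $Q$ be a block of level $i$ or $i+1$, or the whole torus. By (M1), given $\mathcal G(Q^c\cup\Gamma_i)$, the unrevealed parts of different level-$i$ cells are independent. By Efron–Stein,
$$\mathbb E\operatorname{Var}(h\mid\mathcal G(Q^c\cup\Gamma_i))\le\sum_{D\subset Q\text{ cell of level }i}G(D).\tag{5.2}$$

If $Q$ is a cell of level $i+1$, then $G(Q)$ is at most the left side of (5.2) plus $V_Q(\Pi_{Q^c\cup\Gamma_i}h)$, because $\mathcal F_Q\subset\mathcal G(Q^c)$. By (4.1) and Lemma 5.1,
$$\mathbf G_{i+1}\le\mathbf G_i+C\mathbf J_i.$$
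The same argument with $Q=\Lambda_n$ gives $\operatorname{Var}h\le\mathbf G_I+C\mathbf J_I\le C\sum_i\mathbf J_i$. Averaging over the grids proves the first claim.

For (5.1), the case $r>K^I$ follows from the first claim, since then $r\ge cn$. Otherwise, let $i$ be minimal with $K^i\ge r$. For $x$ in a level-$i$ tile $T$, we have $B(x,r)\subset T^+$. Also, (5.2) gives $\sum_RV_R(h)\le\mathbf J_i+C\mathbf G_i$, where the sum is over level-$i$ blocks. Each tile has $O(r^2)$ vertices, so averaging over the grids gives (5.1). ∎

## 6. Reduction of the entropy to small boxes

We first bound the cost of configurations with many crossing components. We then remove the frozen clusters from the conditioning in (5.1). Finally, we split the entropy of a rectangle between two overlapping halves.

### 6.1. Many crossings are costly

**Lemma 6.1.** *For $r\le n/20$, $k\ge1$ and every function $h$ of $\omega$,*
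$$\mathbb E\big[h^2\mathbf 1\{N_{x,r}\ge k\}\big]\le Ck\,V_{B(x,3r)}(h)+Ce^{-ck}\,\mathbb Eh^2.$$

*Proof.* Write $B=B(x,3r)$, $N=N_{x,r}$ and $D=\{N\ge k\}$. The Markov operator $Sh=\mathbb E[\mathbb E[h\mid\mathcal F_B]\mid\omega]$ is self-adjoint. It satisfies $0\le S\le1$ and $\langle h,(1-S)h\rangle=V_B(h)$.

In one step of this chain, a crossing component is retained if its cluster is frozen, which has probability at most $1/2$. By Lemma 3.3, the number of crossing components in the resampled part has a geometric tail. After $t$ steps from $\omega$, the value of $N$ is therefore at most $N'+N''$, where $\mathbb EN'\le2^{-t}N(\omega)$ and $\mathbb Ee^{cN''}\le e^{Ct}$.

At that time, $N\mathbf 1_D\le2N'+2N''\mathbf 1\{N''\ge k/2\}$. Taking $t=2\lceil c'k\rceil$ with $c'$ small gives
$$S^t(N\mathbf 1_D)\le Ce^{-ck}N\quad\text{on }D.$$
The kernel $\mathbf 1_DS^t\mathbf 1_D$ is nonnegative and self-adjoint, so its norm is at most $Ce^{-ck}$. That is, $\|\mathbf 1_DS^{t/2}\|^2\le Ce^{-ck}$. To conclude, write $h=(h-S^{t/2}h)+S^{t/2}h$ and use $\|h-S^{t/2}h\|^2\le\frac t2V_B(h)$. ∎

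Let $\mathcal O_Q$ be generated by the edges outside $E(Q)$, and put $W_Q(h)=\mathbb E\operatorname{Var}(h\mid\mathcal O_Q)$.

**Lemma 6.2.** *For every integer $r\ge1$, $\ \sum_xW_{B(x,r)}(h)\le Cr^2\mathcal E(h)$.*

*Proof.* For $r>n/100$, use Proposition 5.3. Otherwise let $Q=B(x,r)$ and $Q'=B(x,10r)$.

Cover the sphere of radius $6r$ about $x$ by $O(1)$ balls $B(y,r)$ centred on it, and let $N=\sum_yN_{y,r}$. This variable is $\mathcal O_Q$-measurable. It bounds the number of components of $\omega\setminus E(Q)$ that join a neighbour of $Q$ to $(Q')^c$.

Put $\Psi=h-\mathbb E[h\mid\mathcal O_Q]$ and $u=h-\mathbb E[h\mid\mathcal O_{Q'}]$. Then $W_Q(h)=\|\Psi\|^2=\langle\Psi,u\rangle$.

Suppose $N\le k$. Given $\omega$, with probability at least $q^{-k}$, none of the joining components lies in a frozen cluster. In that case the law of the $\mathcal F_{Q'}$-data depends on $\omega$ only through $\mathcal O_Q$. Thin this event so that its conditional probability is exactly $q^{-k}$. On the thinned event, the conditional mean of $\Psi$ given $\mathcal O_Q$ and $\mathcal F_{Q'}$ is zero. Therefore
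$$\big\|\mathbb E[\Psi\mathbf 1\{N\le k\}\mid\mathcal F_{Q'}]\big\|^2\le(1-q^{-k})\|\Psi\|^2\le\varepsilon k\|\Psi\|^2.$$
Splitting $u$ into $\mathbb E[u\mid\mathcal F_{Q'}]$ and the remainder gives
$$\langle\Psi\mathbf 1\{N\le k\},u\rangle\le\|\Psi\|\big(V_{Q'}(h)^{1/2}+\sqrt{\varepsilon k}\,\|u\|\big).$$

On $\{N>k\}$, use Cauchy–Schwarz and apply Lemma 6.1 to $u$, noting that $V_{B(y,3r)}(u)\le V_{Q'}(h)$. Altogether,
$$W_Q(h)\le Ck\,V_{Q'}(h)+C(\varepsilon k+e^{-ck})W_{Q'}(h).$$
Choose $k$, and then $\varepsilon$, so that the last coefficient is at most $1/200$. By (5.1), the quantity $\mathcal W(r)=r^{-2}\sum_xW_{B(x,r)}(h)$ satisfies $\mathcal W(r)\le C\mathcal E(h)+\frac12\mathcal W(10r)$. Iterating proves the lemma. ∎

### 6.2. Splitting a rectangle

The next lemma is proved in the Appendix. In contrast with the quasi-factorization of [C], its two $\sigma$-fields need not be nearly independent.

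**Lemma 6.3.** *Let $\pi$ be a probability measure on a finite set, let $\mathcal X,\mathcal Y$ be $\sigma$-fields, and let $\gamma\ge0$ be a random variable. Suppose $\pi(\alpha\beta e^{-\gamma})\le\pi(\alpha)\pi(\beta)$ for all nonnegative $\mathcal X$-measurable $\alpha$ and $\mathcal Y$-measurable $\beta$. Then, for $f>0$,*
$$\operatorname{Ent}_\pi f\le\pi\big(\operatorname{Ent}(f\mid\mathcal X)\big)+\pi\big(\operatorname{Ent}(f\mid\mathcal Y)\big)+C\,\pi\Big((1+\gamma)\big(\sqrt f-\sqrt{\pi f}\big)^2\Big).$$

In the rest of this section $n$ is large, $\lambda=\log n$, and $f=h^2$ with $h>0$ a function of $\omega$. Take $k=\lceil C_1\lambda\rceil$, with $C_1$ so large that the exponential terms in Lemmas 3.3 and 6.1 are at most $n^{-10}$.

For each power of two $r\le n/20$, fix a maximal set of points at mutual distances greater than $r$. Call the balls $B(y,r)$ around these points *net balls*. A net ball is *crowded* if $N_{y,r}\ge k$. Let $\kappa$ be the total number of crowded net balls. By Lemma 6.1 and (5.1),
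$$\mathbb E[\kappa f]\le C\lambda^2\mathcal E(h)+n^{-7}\mathbb Ef.\tag{6.1}$$

Let $Q$ be an $a\times b$ rectangle with $a/2\le b\le a$ and $a>\lambda^3$. A side of length $n$ is a full circle. Let $w$ be the largest power of $4$ not exceeding $a/(C_2\lambda^2)$, where $C_2$ is a large constant.

Let $N$ count the clusters of size at least $w$ that meet $Q$ or its neighbours. Let $\kappa_Q$ count the crowded net balls with $d(y,Q)\le2w$ for which $B(y,3r+1)$ lies entirely in $Q$ or entirely in $Q^c$.

**Lemma 6.4.** *For every configuration, $N\le\Theta(1+\kappa_Q)$, where $\Theta=C\lambda^6$.*

*Proof.* Some ball $B(z,w/16)$ with $d(z,Q)\le1$ meets $N'\ge cN/\lambda^4$ of the clusters. Each of these meets every diamond $\{y:\|y-z\|_1=t\}$ with $w/8\le t\le w/4$. In particular, $N'\le w$.

We may assume $N'\ge C_3k\lambda$ for a large constant $C_3$, since otherwise the claim holds. Choose a power of two $r_0\in[C_3kw/N',\,2C_3kw/N']$. Then $1\le r_0\le2w/\lambda$.

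Let $\delta(v)$ be the distance from $v$ to the rows and columns containing the sides of $Q$. Each such line meets a diamond at most twice. A diamond can therefore be covered as follows.

- Only $O(1)$ of its vertices have $\delta<10$.
- For each power of two $r<r_0$, its vertices with $10r\le\delta<20r$ are covered by $O(1)$ net balls of radius $r$.
- The remaining vertices are covered by $O(w/r_0)$ net balls of radius $r_0$.

For each of these balls, $B(y,3r+1)$ lies in $Q$ or in $Q^c$. If none of them were crowded, we would have $N'\le Ck(\lambda+w/r_0)\le2CN'/C_3$, which is impossible.

So every diamond meets a crowded ball counted by $\kappa_Q$, of radius at most $r_0$. Such a ball meets $O(r_0)$ diamonds. Hence $\kappa_Q\ge cw/r_0\ge cN'/k$. ∎

Let $\mathcal H_Q^w$ be generated by $\mathcal O_Q$ and the frozen clusters of size less than $w$ that meet $Q^c$. Put
$$H_Q^w=\mathbb E\operatorname{Ent}(f\mid\mathcal H_Q^w).$$
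This quantity increases when $w$ decreases.

Let $s=\lceil a/\lambda\rceil$ and $a'=\lceil a/2\rceil+s$. We will always have $a=n$ or $a\le2n/3$. In both cases $Q=A\cup B$ for two $a'\times b$ rectangles with $d(Q\setminus A,Q\setminus B)\ge s$. When $a=n$, they overlap at both ends.

**Proposition 6.5.** *We have*
$$H_Q^w\le H_A^w+H_B^w+C\Theta\big(W_Q(h)+\mathbb E[\kappa_Qf]+n^{-7}\mathbb Ef\big).$$

*Proof.* Write $\mathcal H=\mathcal H_Q^w$. Let $\pi$ be the conditional law, given $\mathcal H$, of $\omega$ and the frozen clusters of size less than $w$. Summing over the larger frozen clusters and using (M2) gives $\pi=q^N\mu/z$. Here $\mu$ is a measure $\mu_w^\xi$ on $E(Q)$, and $z=\mu(q^N)$.

Take $\mathcal X=\mathcal H_A^w$ and $\mathcal Y=\mathcal H_B^w$. Under $\mu$, conditioning on $\mathcal Y$ changes the labelling only within distance $w$ of $Q\setminus B$. Apply Proposition 3.2(a), with $U$ the $1$-neighbourhood of $Q\setminus A$. Since $s/w\ge C_2\lambda$, the law of the $\mathcal X$-data changes by a factor at most $2$. Hence, for $\alpha,\beta$ as in Lemma 6.3,
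$$\pi(\alpha\beta q^{-N})=\mu(\alpha\beta)/z\le2\mu(\alpha)\mu(\beta)/z\le2z\,\pi(\alpha)\pi(\beta).$$
So Lemma 6.3 applies with $e^\gamma=2zq^N$. Since $1/z=\pi(q^{-N})$, Jensen's inequality gives $\gamma\le1+N+\mathbb E[N\mid\mathcal H]$.

Put $N^*=(N-2\Theta)_+$ and $\bar f=\mathbb E[f\mid\mathcal H]$. We have
$$\mathbb E\big(h-\sqrt{\bar f}\big)^2\le2\,\mathbb E\operatorname{Var}(h\mid\mathcal H)\le2W_Q(h),\qquad\big(h-\sqrt{\bar f}\big)^2\le f+\bar f.$$
Averaging Lemma 6.3 over $\mathcal H$ therefore gives
$$H_Q^w-H_A^w-H_B^w\le C\Theta W_Q(h)+C\,\mathbb E\big[(N^*+\mathbb E[N^*\mid\mathcal H])f\big].$$
By Lemma 6.4, $N^*\le\Theta\kappa_Q$. It remains to bound $\mathbb E[N^*\mid\mathcal H]$.

Let $\omega'$ be $\omega$ with the edges of all frozen clusters meeting $Q^c$ closed. Given $\omega$ and $\mathcal H$, each cluster counted by $N$ is removed with probability at most $\varepsilon\le1/4$. So $N(\omega')\ge N(\omega)/2$ with conditional probability at least $1/2$. Applying Lemma 6.4 to $\omega'$,
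$$\mathbb E[N^*\mid\mathcal H]\le4\,\mathbb E[(N(\omega')-\Theta)_+\mid\mathcal H]\le4\Theta\,\mathbb E[\kappa_Q(\omega')\mid\mathcal H].$$

A ball outside $Q$ that is crowded in $\omega'$ is also crowded in $\omega$, and the latter event is $\mathcal H$-measurable. A ball inside $Q$ is crowded in $\omega'$ with probability at most $n^{-10}$ given $\mathcal F_Q\supset\mathcal H$, by Lemma 3.3. Hence $\mathbb E[\kappa_Q(\omega')\mid\mathcal H]\le\kappa_Q(\omega)+n^{-7}$. ∎

## 7. Proof of the main results

The case $q=1$ is the classical product chain, so assume $q>1$.

### 7.1. Proof of Theorem 1.1

For $p\le p_c$ and $n\ge100$, this is Proposition 5.3. For $n<100$, compare with a product measure.

If $p>p_c$, the dual configuration has a density between $q^{-2}$ and $q^2$ with respect to the torus measure at the dual parameter $p^\star<p_c$ [BD, Section 1]. Also, $\mathcal E(h)$ is within absolute constants of $p(1-p)\sum_e\mathbb E(\nabla_eh)^2$, where $\nabla_e h$ is the change in $h$ when $e$ is flipped. Since $p^\star(1-p^\star)\asymp p(1-p)$, the inequality transfers from $p^\star$ to $p$. ∎

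### 7.2. Proof of Theorem 1.2

The same bounded change of measure transfers log-Sobolev inequalities. So we may assume that $p\le p_c$ and that $n$ is large. Define
$$\mathbf H(a,b,w)=\frac1{ab}\sum_{x\in\Lambda_n}H^w_{x+[0,a)\times[0,b)},$$
so that $\mathbf H(n,n,w)=\operatorname{Ent}f$.

Sum Proposition 6.5 over translations. Each crowded ball is counted for $O(a^2)$ translates, and $2a'/a\le1+C/\lambda$. By Lemma 6.2 and (6.1),
$$\mathbf H(a,b,w)\le(1+C/\lambda)\,\mathbf H(a',b,w)+C\lambda^8\mathcal E(h)+n^{-4}\mathbb Ef.$$
Iterate this bound, always splitting the longer side. At each step, lower $w$ to its prescribed value, which only increases $\mathbf H$. After $O(\lambda)$ steps both sides are at most $\lambda^3$, and the accumulated prefactor is bounded.

For a measure whose smallest atom is $\pi_*$, one has $\operatorname{Ent}(h^2)\le C\log(1/\pi_*)\operatorname{Var}h$ [DS, Appendix]. So the final rectangles satisfy $H_Q^w\le H_Q^1\le C_p\lambda^6W_Q(h)$. Applying Lemma 6.2 once more gives
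$$\operatorname{Ent}(h^2)\le C_p\lambda^9\mathcal E(h)+\mathbb Eh^2.$$
This extends to signed $h$, since $\mathcal E(|h|)\le\mathcal E(h)$.

Rothaus' inequality [R] states that $\operatorname{Ent}(h^2)\le\operatorname{Ent}((h-\mathbb Eh)^2)+2\operatorname{Var}h$. Together with Theorem 1.1, it removes the term $\mathbb Eh^2$ and proves the log-Sobolev inequality.

By [DS, Theorem 3.7], $t_{\rm mix}$ is at most a constant times the log-Sobolev constant times $1+\log\log(1/\min\phi)$. The last factor is $O(\log n)$, which gives the upper bound on $t_{\rm mix}$.

For the lower bound, monotonically couple the chain $X_t$ started from all edges open with a stationary chain $Y_t$. Then $|X_t|-|Y_t|$ is at least the number of edges that are closed in $Y_0$ and have not been updated by time $t$. That number dominates a $\mathrm{Binomial}(2n^2,(1-p)e^{-t})$ variable. Theorem 1.1 gives $\operatorname{Var}|Y_t|\le Cn^2$. By Chebyshev's inequality, at $t=\log n-C_p$ the laws of $|X_t|$ and $|Y_t|$ are at distance greater than $1/4$. ∎

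### 7.3. Proof of Corollary 1.3

We follow [CS]. Define $t_n$ by $\chi(t_n)=1/2$. Since $\chi$ is at least twice the total variation distance, $t_n\ge t_{\rm mix}\ge\log n-C_p$. Theorem 1.1 gives $\chi(t+s)\le e^{-s/C}\chi(t)$. Hence, for $0\le s\le t_n$,
$$\chi(t_n+s)\le\tfrac12e^{-s/C},\qquad\chi(t_n-s)\ge\tfrac12e^{s/C}.\qquad∎$$

## 8. Appendix

*Proof of Lemma 4.2.* Let $u=\sum_Su_S$ be the Efron–Stein decomposition, so that $v_T=\sum_{S\ni T}\|u_S\|^2$. Let $\mathcal R$ be the set of coordinates read.

First let $g=\sum_{|S|=k}g_S$ be homogeneous of degree $k\ge1$. Given $\mathcal A$, the unread coordinates are independent with their original laws. As a function of them, $g$ has degree-$k$ part $\sum_{S\cap\mathcal R=\emptyset}g_S$. Thus
$$\mathbb E[g^2\mid\mathcal A]\ge\mathbb E[g\mid\mathcal A]^2+\sum_{S\cap\mathcal R=\emptyset}\|g_S\|^2.$$
Taking expectations,
$$\|\mathbb E[g\mid\mathcal A]\|^2\le\sum_S\mathbb P(S\cap\mathcal R\ne\emptyset)\|g_S\|^2.\tag{8.1}$$

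Now split $u-\mathbb Eu$ into three parts. The terms with $S\cap\mathcal T_0\ne\emptyset$ have squared norm at most $\sum_{T\in\mathcal T_0}v_T$. The other terms with $|S|>\delta^{-1/2}$ have squared norm at most $\sqrt\delta\sum_T v_T$.

Let $g^{(k)}$ be the degree-$k$ part of what remains. By (8.1) and Cauchy–Schwarz, the conditional expectation of this remainder has squared norm at most
$$\Big(\sum_{k\le\delta^{-1/2}}\sqrt{k\delta}\,\|g^{(k)}\|\Big)^2\le\sqrt\delta\sum_Tv_T.$$
Combining the three bounds proves the lemma. ∎

*Proof of Lemma 6.3.* Normalize so that $\pi f=1$. Let $f_1,f_2$ be the conditional expectations of $f$ given $\mathcal X$ and $\mathcal Y$. By the chain rule for entropy, we must bound $\pi(f\log(f_1f_2/f))$.

Put $D=\pi((\sqrt f-1)^2)$. By Jensen's inequality, $\pi((\sqrt{f_i}-1)^2)\le D$ for $i=1,2$. For $t>0$, write $t=t^\flat(1+t^\sharp)$, where $t^\flat=\min(t,4)$ and $t^\sharp=(t/4-1)_+$. Then
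$$(t^\flat-1)^2\le9(\sqrt t-1)^2,\qquad t^\sharp\le(\sqrt t-1)^2.$$
With $\alpha=f_1^\sharp$, $\beta=f_2^\sharp$ and $\rho=1+f^\sharp$,
$$f\log\frac{f_1f_2}{f}=f\log\frac{f_1^\flat f_2^\flat}{f^\flat}+f\log\frac{(1+\alpha)(1+\beta)}{\rho}.$$

By $\log x\le x-1$ and $\pi f_i^\flat\le1$, the first term has mean at most
$$\pi(\rho f_1^\flat f_2^\flat)-1\le16D+\pi\big((f_1^\flat-1)(f_2^\flat-1)\big)\le25D.$$

For the second term, note that $f\le4\rho$ and
$$\frac{(1+\alpha)(1+\beta)}\rho\le\Big(1+\frac{\alpha+\beta}\rho\Big)\Big(1+\frac{\alpha\beta}\rho\Big).$$
So it is at most $4(\alpha+\beta)+4\rho\log(1+\alpha\beta/\rho)$.

If $\rho\le2$, the last summand is at most $8(\alpha+\beta)$. If $\rho>2$, the inequality $\log(1+x)\le\gamma+xe^{-\gamma}$ bounds it by $8\gamma f^\sharp+4\alpha\beta e^{-\gamma}$.

Finally, $\pi(\alpha+\beta)\le2D$, $f^\sharp\le(\sqrt f-1)^2$, and $\pi(\alpha\beta e^{-\gamma})\le\pi(\alpha)\pi(\beta)\le D$. ∎
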